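\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{lmodern,microtype}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\Seg}{\mathsf S}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Bred}{\leq_B}
\title{A least unpinned Borel equivalence relation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct an unpinned Borel equivalence relation that is Borel
reducible to every unpinned Borel equivalence relation. It is equality
of countable sets of reals, restricted to the initial segments of the
linear orders generated by a simplified $(\omega,1)$-morass. This
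answers a question of Kechris. It follows that a Borel equivalence
relation, of any Borel rank and not necessarily induced by a group
action, is pinned exactly when this one relation does not reduce to
it. The main step is a canonization theorem for analytic equivalence
relations on these initial segments.
\end{abstract}

\section{Introduction}\label{sec:intro}

Borel reducibility measures how hard it is to classify the points of
a Polish space up to an equivalence relation. A dividing line in this
hierarchy is best understood when one relation accounts for everything
on its complicated side. By Silver's theorem \cite{Silver}, equality
of reals is the least Borel equivalence relation with uncountably
many classes. By the theorem of Harrington, Kechris and Louveau
\cite{HKL}, eventual equality is the least one that is not smooth.

Pinnedness is a dividing line defined by forcing. Informally, an
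equivalence relation is unpinned if some forcing adds a new class
that does not depend on the generic filter. The basic example is
$=^+$, equality of countable sets of reals, for which the set of
ground model reals gives such a class after a collapse. The idea
comes from Hjorth's work on groups with a complete left-invariant
metric \cite{Hjorth}. It was isolated by Kanovei and Reeken
\cite{KanoveiReeken} and developed in the books
\cite{Kanovei,LarsonZapletal}. A recent survey is \cite{Shani}.

Kechris asked whether there is a least unpinned Borel equivalence
relation; see \cite[Question~2]{KanoveiReeken}. The first candidate
was $=^+$. Kanovei and Reeken report an example of Hjorth strictly
below it, and Zapletal \cite{Zapletal} constructed unpinned relations
strictly below it from Borel graphs with cliques of bounded
uncountable size. Panagiotopoulos and Shani \cite{PanagiotopoulosShani}
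found a relation that has the same pinned cardinal as the smallest of
Zapletal's examples but does not reduce to it. They asked whether
these two relations, if incomparable, form a basis for the unpinned
relations. These results exclude particular candidates and leave the
question itself open.

We answer the question of Kechris affirmatively, in ZFC.

\begin{theorem}\label{thm:main}
There is an unpinned Borel equivalence relation $\Seg$ such that
$\Seg\Bred E$ for every unpinned Borel equivalence relation $E$.
\end{theorem}

The relation $\Seg$ is equality on an explicit family of countable
linearly ordered sets of reals, which we call segments. An unpinned
relation $E$ gives a homomorphism from $\Seg$ to $E$ that separates
nested segments. Most of the work goes into separating the other
pairs, which cannot all be made mutually generic. We show that if
such pairs cannot be avoided, then six of them can be joined into a
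path between two nested segments.

Several ingredients are adapted from earlier work. The finite system
of Section~\ref{sec:prelim} is the finite part of a simplified
$(\omega,1)$-morass in the sense of Velleman \cite{Velleman}; see also
Todorcevic's construction schemes \cite{Todorcevic}. The amalgamation
in Section~\ref{sec:homomorphism} follows the method of Keisler
\cite{Keisler} and Shelah \cite{Shelah}, and Larson and Zapletal
\cite[Chapter~2]{LarsonZapletal} study pinnedness through countable
models. Lemma~\ref{lem:persistence} is a combinatorial forcing
argument in the style of \cite{GalvinPrikry}, and
Lemma~\ref{lem:ramsey} uses the Galvin--Glazer method of idempotent
ultrafilters \cite{HindmanStrauss}. For canonization of analytic
equivalence relations in general, see \cite{KSZ}.

Section~\ref{sec:prelim} defines $\Seg$, and
Section~\ref{sec:unpinned} shows that it is unpinned.
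Section~\ref{sec:homomorphism} constructs the homomorphism.
Section~\ref{sec:copies} derives Theorem~\ref{thm:main} from a
canonization theorem. Sections~\ref{sec:pauses} and~\ref{sec:ramsey}
supply the tools for that theorem, which is proved in
Sections~\ref{sec:descending} and~\ref{sec:ascending}.
Section~\ref{sec:consequences} records some consequences.

\section{Preliminaries}\label{sec:prelim}

\subsection{Reductions and pinned relations}
Our reference for descriptive set theory is \cite{Kechris}. We write
$E\Bred F$ if there is a Borel map $h$ with
$x\,E\,y\Leftrightarrow h(x)\,F\,h(y)$. An analytic equivalence
relation $E$ on a Polish space $Y$ is \emph{unpinned} if there are a
poset $\PP$ and a $\PP$-name $\tau$ for a point of $Y$ with two
properties. First, $\PP\times\PP$ forces the left and right
evaluations of $\tau$ to be equivalent. Second, $\PP$ forces that
$\tau$ is equivalent to no point of the ground model. Otherwise $E$
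is \emph{pinned}. A relation that Borel reduces to a pinned relation
is pinned \cite[Chapter~17]{Kanovei}.

\subsection{Positions, words, and gaps}
We define integers $1\leq\sigma_n<\theta_n$ with $\theta_0=2$ and
$\theta_{n+1}=2\theta_n-\sigma_n$. The indices $n$, called
\emph{levels}, are divided into consecutive \emph{rounds}. A round
that starts at level $n$ has $\theta_n-1$ levels, on which $\sigma$
takes the values $1,\dots,\theta_n-1$. Every positive integer
therefore equals $\sigma_n$ for infinitely many $n$.

The elements of $\theta_n=\{0,\dots,\theta_n-1\}$ are the
\emph{positions} at level $n$. Define increasing maps
$f_n^0,f_n^1:\theta_n\to\theta_{n+1}$ by
\[
 f_n^0(t)=t,\qquad
 f_n^1(t)=\begin{cases}t&\text{if }t<\sigma_n,\\
 t+\theta_n-\sigma_n&\text{if }t\geq\sigma_n.\end{cases}
\]
Each position at level $n+1$ is $f_n^0(t)$ or $f_n^1(t)$ for exactly
one $t$, its \emph{parent}.

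A \emph{word} on $[m,n)$ is a map $w:[m,n)\to\{0,1\}$. Composing the
maps $f_k^{w(k)}$ gives $f^w:\theta_m\to\theta_n$, and we call
$f^w(t)$ the \emph{image} of $t$. Two words \emph{keep $t$ together}
if they give it the same image. Since parents are unique, its images
then agree at all intermediate levels, and $\sigma$ exceeds the
current image wherever the letters differ. Hence the words also keep
together all smaller positions. If they do not keep $t$ together,
they \emph{separate} it at the first level where the letters differ
and $\sigma$ is at most its current image.

A \emph{gap} at level $m$ is an integer $g$ with $0<g<\theta_m$,
thought of as lying between the positions $g-1$ and $g$. A gap $g'$
at a later level \emph{refines} $g$ along $w$ if
$f^w(g-1)<g'\leq f^w(g)$. A \emph{lift at $g$} is a word
$0\cdots01$ whose last letter is at a level $n$ with $\sigma_n=g$. It
fixes the positions below $g$ and sends the others to positions
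$\geq\theta_n$. The level $n$ of a lift can be taken as late as we
wish.

\subsection{Segments}
A \emph{branch} is a sequence $x\in\prod_n\theta_n$ in which $x(n)$
is always the parent of $x(n+1)$. For $a\in2^\N$, let $L_a(n)$ be the
set of branches with $x(m+1)=f_m^{a(m)}(x(m))$ for all $m\geq n$.
Each position $t$ at level $n$ lies on a unique member of $L_a(n)$,
its \emph{continuation} $t^a$. The countable set
$L_a=\bigcup_nL_a(n)$ is linearly ordered by eventual domination,
with the zero branch as its least element. It does not change when
finitely many letters of $a$ are changed.

By the remark on keeping positions together, $L_a\cap L_b$ is an
initial segment of both $L_a$ and $L_b$. We write $x<y$ if this holds
in some $L_a$. Every $L_b$ that contains $y$ then contains $x$, so
$<$ is a partial order on branches.

A \emph{segment} is a nonempty proper initial segment of some $L_a$.
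Let $X$ be the set of all $(a,I)$ with $I$ a segment of $L_a$. We code
$(a,I)$ by $a$ and the numbers $i(n)=|I\cap L_a(n)|$. This makes $X$
an open subset of a compact metrizable space. For large $n$, the
number $i(n)$ is a gap and $i(n+1)$ refines it along $a$. Conversely,
successively refining gaps at infinitely many levels determine a
segment. Define
\[
 (a,I)\mathrel{\Seg}(b,I')\quad\Longleftrightarrow\quad I=I'.
\]
The set $I$ can be enumerated in a Borel way from $(a,I)$. Thus
$\Seg$ is Borel and $\Seg\Bred{=^+}$. We omit $a$ from the notation
when only $I$ matters.

\section{The relation $\Seg$ is unpinned}\label{sec:unpinned}

A branch is \emph{idle} in the round $[n,n')$ if it is constant on
$[n,n']$. It is \emph{slow} if it is idle in infinitely many rounds.

\begin{lemma}\label{lem:bound}
If $y_0\leq y_1\leq\cdots$ are slow branches, then some slow branch
lies strictly above all of them.
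\end{lemma}

\begin{proof}
We may assume that $y_0$ is the zero branch. Choose $a_k$ with
$y_k\in L_{a_k}$. We construct $a$, and let $z$ be the continuation
along $a$ of position $1$ at level $0$. At stage $k$ the word $a$ is
defined below a level $n$ such that $y_0,\dots,y_k\in L_{a_k}(n)$ and
$z(n)>y_k(n)$.

Copy $a_k$ up to a level $m$ with
$y_0,\dots,y_{k+1}\in L_{a_{k+1}}(m)$. Then copy $a_{k+1}$ up to a
round in which $y_{k+1}$ is idle. The smaller $y_l$ are idle in that
round too. In it, put the letter $1$ at the level where $\sigma$ is
one more than the position of $y_k$, and put $0$ elsewhere. This
leaves $y_0,\dots,y_k$ in place and moves $z$ above $y_{k+1}$. Copy
$a_{k+1}$ up to another round in which $y_{k+1}$ is idle, and fill
that round with zeros. This ends stage $k$.

The branch $y_k$ follows $a$ from stage $k$ on, so $y_k<z$ in $L_a$.
The branch $z$ is idle in the last round of every stage.
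\end{proof}

\begin{proposition}\label{prop:unpinned}
The relation $\Seg$ is unpinned.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:bound} gives a strictly increasing sequence
$(y_\alpha)_{\alpha<\omega_1}$ of slow branches. Let
$I=\{x:\exists\alpha\ x\leq y_\alpha\}$. After collapsing $\omega_1$,
apply the lemma to a cofinal subsequence. It shows that $I$ is a
segment of some $L_a$ in the extension. A name for such a point
$(a,I)$ witnesses that $\Seg$ is unpinned, since $I$ is a fixed
uncountable set of the ground model.
\end{proof}

\section{A homomorphism into an unpinned relation}\label{sec:homomorphism}

Call $x$ a \emph{limit branch} if $x(n)=\sigma_n$ and
$x(n+1)=\theta_n$ for infinitely many $n$. Write $I_x$ for the
segment $\{y:y<x\}$.

\begin{proposition}\label{prop:homomorphism}
Let $E$ be an unpinned Borel equivalence relation on $Y$. There is a
Borel map $h:X\to Y$ with the following properties.
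\begin{enumerate}
\item The $E$-class of $h(a,I)$ depends only on $I$.
\item If $x$ is a limit branch and the segment $I$ contains a branch
above $x$, then $h(I_x)$ and $h(I)$ are not $E$-equivalent.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $Y=\N^\N$. Let $\PP,\tau$ witness that $E$ is
unpinned. Fix trees $U,U'$ projecting to $E$ and to its complement.
By Shoenfield absoluteness they do so in all forcing extensions. Put
$H=(H_\lambda,\in,\PP,\tau,U,U')$ for a large regular $\lambda$.

Let $M$ be a countable $\omega$-model of the theory of $H$, possibly
ill-founded. A filter $G$ meeting the dense sets of $M$ evaluates
every name for a real in $M$. The model has a
$\PP\times\PP$-name for a witness in $U$ that the two evaluations of
$\tau$ are equivalent. Given two generic filters, we can choose a
third that is mutually generic with each. So all the reals $\tau^G$
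lie in one $E$-class $c(M)$. Names for witnesses in $U'$ show in the
same way that
\begin{equation}\label{eq:new}
 \text{no real of $M$ belongs to $c(M)$.}
\end{equation}

Take a continuous increasing chain $(N_\alpha)_{\alpha<\omega_1}$ of
countable elementary submodels of $H$, with bijections
$e_\alpha:\N\to N_\alpha$ such that $e_\alpha\in N_{\alpha+1}$. The
following functions of increasing tuples of countable ordinals will
be called \emph{labels}:
\begin{itemize}
\item for a formula $\chi$ with specified parameters of the form
$e_{\alpha_p}(l)$, and an index $q$, the least $k$ such that
$H\models\chi(e_{\alpha_q}(k))$, or a dummy value if there is none;
\item for each $k$, the value $e_\alpha(k)$ if it is a natural
number, and a dummy value otherwise;
\item the number $e_\beta^{-1}(e_\alpha)$, for $\alpha<\beta$.
\end{itemize}
There are countably many labels, each with countably many values.

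Call a set $A$ of increasing $r$-tuples \emph{large} if there are
stationarily many $\alpha_1$ for which there are stationarily many
$\alpha_2$, and so on, such that $(\alpha_1,\dots,\alpha_r)\in A$.
Every countable partition of a large set has a large piece. We choose
large sets $A_n$ of increasing $\theta_n$-tuples of limit ordinals so
that:
\begin{enumerate}
\item[(i)] if $\xi\in A_{n+1}$, then $\xi\circ f_n^0$ and
$\xi\circ f_n^1$ are in $A_n$;
\item[(ii)] each of the first $n$ labels, evaluated at any fixed
coordinates, is constant on $A_n$;
\item[(iii)] if $\xi\in A_{n+1}$ and $k<n$, then
$e_{\xi(\theta_n)}(k)\in N_{\xi(\sigma_n)}$.
\end{enumerate}
Given $A_n$, the $\sigma_n$-tuples $\zeta$ whose section
$A_\zeta=\{\eta:\zeta^\frown\eta\in A_n\}$ is large form a large set.
For each such $\zeta$, Fodor's lemma gives $\beta<\omega_1$ and a
large $A'_\zeta\subseteq A_\zeta$ with $e_{\eta'(0)}(k)\in N_\beta$
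for all $\eta'\in A'_\zeta$ and $k<n$. The increasing tuples
$\zeta^\frown\eta^\frown\eta'$ with $\eta\in A_\zeta$,
$\eta(0)>\beta$ and $\eta'\in A'_\zeta$ form a large set satisfying
(i) and (iii). A large subset of it satisfies (ii).

For a segment $I$, introduce constants $(x,k)$ with $x\in I$ and
$k\in\N$. Given $\xi\in A_n$, read $(x,k)$ as $e_{\xi(x(n))}(k)$. By
(i) and (ii), every label of a finite tuple from $I$ has a fixed value
for all large $n$ and all $\xi\in A_n$. So does the truth value in $H$
of every sentence in these constants. The sentences that are
eventually true form a complete theory with witnesses, and its term
model $M_I$ is an $\omega$-model. For each $x\in I$, the constants
$(x,k)$ form an elementary submodel $M_x$. These submodels increase
with $x$, and $M_I$ depends only on $I$. Choose a code for $M_I$ and a
generic filter $G$ in a Borel way from $(a,I)$, and put
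$h(a,I)=\tau^G$. This gives (1).

Let $x$ and $I$ be as in (2). By (iii), every $(x,k)$ equals some
$(y,l)$ with $y<x$. Thus $M_{I_x}=M_x$. Since $I$ has a branch above
$x$, the third kind of label puts the enumeration $k\mapsto(x,k)$ of
$M_x$ into $M_I$. Hence $M_I$ contains an $M_x$-generic filter and the
corresponding value of $\tau$. So $c(M_{I_x})$ contains a real of
$M_I$, and it differs from $c(M_I)$ by \eqref{eq:new}.
\end{proof}

\section{Copies and the canonization theorem}\label{sec:copies}

\subsection{Copies}
A \emph{copy} $\varphi$ consists of levels $0=\ell_0<\ell_1<\cdots$,
nondecreasing surjections $\pi_n:\theta_{\ell_n}\to\theta_n$, and
words $w_n^0,w_n^1$ on $[\ell_n,\ell_{n+1})$, subject to the three
conditions below. The two words form \emph{step $n$}. The set
$\pi_n^{-1}(t)$ is \emph{block $t$}, and its least element is the
\emph{boundary} $\beta_n(t)$.
\begin{enumerate}
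\item[(C1)] $\pi_{n+1}\circ f^{w_n^\varepsilon}
=f_n^\varepsilon\circ\pi_n$ for $\varepsilon=0,1$.
\item[(C2)] The two words keep together all positions in the blocks
$t<\sigma_n$.
\end{enumerate}
Each block then has a \emph{center} $c_n(t)$, defined by $c_0=\id$
and $c_{n+1}\circ f_n^\varepsilon=f^{w_n^\varepsilon}\circ c_n$.
\begin{enumerate}
\item[(C3)] For $t\geq\sigma_n$, the word $w_n^0$ has the letter $0$
at the level where the two words separate $c_n(t)$.
\end{enumerate}
The copy is \emph{trivial below $n$} if $\ell_m=m$ for $m\leq n$ and
$w_m^\varepsilon$ is the single letter $\varepsilon$ for $m<n$.

Let $\varphi(a)$ be the concatenation of the words $w_n^{a(n)}$. The
\emph{fiber} over $x\in L_a$ consists of the continuations along
$\varphi(a)$ of the positions in block $x(n)$, for all $n$ with
$x\in L_a(n)$. By (C1) and (C2) it depends only on $x$. Distinct
branches have disjoint fibers, and $L_{\varphi(a)}$ is the ordered
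sum of the fibers over $L_a$. Let $\varphi(I)$ be the union of the
fibers over $I$. Its gap at level $\ell_n$ is $\beta_n(i(n))$. Thus
$\varphi$ acts continuously on $X$, and it preserves and reflects
inclusion of segments. Copies are closed under composition.

\subsection{Building steps}
Suppose that $\ell_n$ and $\pi_n$ are given. An \emph{open step}
consists of words $w^0,w^1$ on some $[\ell_n,\ell)$ satisfying (C2),
together with, for each $\varepsilon$, a division of $\theta_\ell$
into $\theta_n$ consecutive \emph{$\varepsilon$-blocks}. We require
that $w^\varepsilon$ send block $t$ into $\varepsilon$-block $t$, and
that the first $\sigma_n$ blocks of the two divisions coincide. Their
union is an interval $[0,r)$.

To \emph{close} the step, we append words that fix $[0,r)$ and send
the remaining $0$-blocks below the remaining $1$-blocks. We then
choose $\pi_{n+1}$ so that $\varepsilon$-block $t$ is sent into block
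$f_n^\varepsilon(t)$. When we say that one word lifts, the other
receives zeros. We use three closings.

\emph{Plain closing.} The word $w^1$ lifts at $r$.

\emph{Shuffled closing.} First $w^1$ lifts at $r$, so late that the
positions $r,\dots,r+\theta_n-1$ lie below the remaining $1$-blocks.
Call these positions \emph{spares}, and follow them along $w^1$. Put
$r'=r$. For $t=\sigma_n,\dots,\theta_n-1$ in turn:
\begin{enumerate}
\item[(a)] $w^0$ lifts at $r'$, and $r'$ is reset to be just above
the lowest spare not yet used;
\item[(b)] $w^1$ lifts at $r'$, and $r'$ is reset to be just above
the current image of $0$-block $t$.
\end{enumerate}
Positions below $r'$ never move again during the step. So the final
order above $r$ is: a spare, $0$-block $\sigma_n$, a spare, $0$-block
$\sigma_n+1$, and so on, followed by the unused spares and the
$1$-blocks. Put the first spare in block $\sigma_n-1$. Put every
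other spare in the same block as the $0$-block preceding it.

\emph{Graded closing with parameter $\delta\in\{0,1\}$.} This is used
only when the open step has empty words. For
$t=\theta_n-1,\dots,\sigma_n$ in decreasing order, $w^1$ lifts at
$c_n(t)$ and then $w^\delta$ lifts at $\beta_n(t)$. Finally $w^1$
lifts at $r$. A position of block $t\geq\sigma_n$ that lies below the
center is thus separated by the lift of $w^\delta$ at $\beta_n(t)$.

In all our open steps, either $w^0=w^1$, or the copy is trivial below
$n$ and $w^\varepsilon$ begins with $\varepsilon$. In these cases the
closings satisfy (C3). In particular, a step may begin with any word
common to $w^0$ and $w^1$, with any refinement of the boundaries along
that word.

\subsection{Nested segments}

\begin{lemma}\label{lem:nested}
Let $E$ and $h$ be as in Proposition~\ref{prop:homomorphism}. There
is a copy $\varphi$ such that $h(\varphi(I))$ and $h(\varphi(I'))$
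are inequivalent whenever $I\subsetneq I'$.
\end{lemma}

\begin{proof}
If $I\subsetneq I'\subseteq L_a$, then $I$ is also a segment of
$L_a$. Let $Z$ be the Polish space of these triples $(a,I,I')$. A
basic open set is given by a finite word and two gaps at its final
level. We claim that $D=\{(a,I,I'):h(I)\,E\,h(I')\}$ is meager.

Otherwise $D\supseteq V\cap\bigcap_kO_k$ for a basic open $V$ and
dense open sets $O_k$. We build words $a,a'$ of equal length and
numbers $g<x<g''-1$ such that $(a,g,g'')$ and $(a',g,x)$ determine
subsets of $V$. To start, append to the word defining $V$ a late lift
at its upper gap, and let $x$ and $g''$ be refinements of that gap.
From then on $x$ is followed as a position along $a$. At stage $k$ do
the following.
\begin{enumerate}
\item Extend $(a,g,g'')$ into $O_k$, giving $a'$ the same letters.
\item Extend $(a',g,x)$ to some $(a',g,g')$ inside $O_k$, giving $a$
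the same letters. If $g'$ is less than the new position $x$, let $a'$
alone lift at $g'$. Then $x$ refines $g'$ along $a'$.
\item Let both words lift at $x$.
\end{enumerate}
The positions below $x$ at the end of a stage are kept together
forever. In the limit, $x$ is therefore a limit branch, and we obtain
$(a',I,I_x)\in D$ and $(a,I,I'')\in D$, where $I''$ contains a branch
above $x$. This contradicts Proposition~\ref{prop:homomorphism}.

Now choose decreasing dense open sets $O_n$ whose intersection misses
$D$. Build step $n$ of $\varphi$ by running through all words on
$[0,n)$ and all pairs of gaps at level $n$. For each choice, append a
common word and refine the boundaries so that its image determines a
subset of $O_n$. Then close plainly. Every image triple lies in
$\bigcap_nO_n$.
\end{proof}

Sections~\ref{sec:pauses}--\ref{sec:ascending} prove the following
theorem.

\begin{theorem}\label{thm:canonization}
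Let $F\supseteq\Seg$ be an analytic equivalence relation on $X$ that
relates no two segments $I\subsetneq I'$. There is a copy $\psi$ such
that $\psi(I)\,F\,\psi(I')$ if and only if $I=I'$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} from
Theorem~\ref{thm:canonization}]
The relation $\Seg$ is unpinned by Proposition~\ref{prop:unpinned}.
Given $E$, take $h$ from Proposition~\ref{prop:homomorphism} and
$\varphi$ from Lemma~\ref{lem:nested}. Apply
Theorem~\ref{thm:canonization} to the pullback of $E$ under
$h\circ\varphi$. Then $h\circ\varphi\circ\psi$ reduces $\Seg$ to $E$.
\end{proof}

\section{Pairs and pauses}\label{sec:pauses}

\subsection{Ascending and descending pairs}
From now on a \emph{pair} is a point $p=(a,I,b,I')$ of $X^2$ in which
neither segment contains the other. It has two \emph{sides}, and
$I\cap I'=L_a\cap L_b$. Branches in this set are \emph{low}, and the
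other branches of $L_a$ and $L_b$ are \emph{high}. A position is low
or high on a side according to its continuation on that side.

On each side, let $j(n)$ be the number of low positions at level $n$,
and let $i(n)$ be the gap of the segment. We consider only levels so
late that $j(n)<i(n)<\theta_n$ on both sides. We call $j(n)$ and
$i(n)$ the \emph{gaps of the side}.

A position $t$ at level $n$ is \emph{shared} if $t^a=t^b$. The shared
positions form an interval $[0,k(n))$, and they are low. A
\emph{ghost} at level $n$ is a low branch that belongs to exactly one
of $L_a(n)$ and $L_b(n)$. A level $n$ is a \emph{cut} if
$a(n)\neq b(n)$. In that case $k(n)\leq\sigma_n$, and the cut is
\emph{exact} if $k(n)=\sigma_n$.

\begin{lemma}\label{lem:ghost}
Let $x$ be a ghost at level $n$. There is an exact cut $m\geq n$ such
that $x$ is a ghost at level $m$, the side of $x$ has the letter $0$
at $m$, and $x(m+1)$ is shared.
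\end{lemma}

\begin{proof}
Say $x\in L_a(n)$, and let $m$ be the last level with
$x\notin L_b(m)$. Then $m$ is a cut, $x(m)\geq\sigma_m$, and $x(m+1)$
is shared. The positions below $\sigma_m$ are fixed by both letters
and lie below $x(m+1)$. They are therefore shared, and $m$ is exact.
If $a(m)=1$, then $x$ lies above all of $L_b(m)$. This is impossible,
because $L_b(m)$ contains a high branch.
\end{proof}

A pair is \emph{ascending} if it has ghosts at infinitely many
levels. It is \emph{descending from $n$} if it has no exact cut
$m\geq n$. In the latter case Lemma~\ref{lem:ghost} shows that
$j(m)=k(m)$ on both sides for $m\geq n$, and $k(m)<\sigma_m$ at every
cut $m\geq n$. A descending pair has arbitrarily late cuts $m$ with
$\sigma_m<i(m)$ on both sides. Indeed, the lowest high position of
any late level is separated at such a cut.

Copies preserve both notions. A ghost at level $n$ gives a ghost at
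level $\ell_n$. If $p$ is descending from $n$, then each cut of
$\varphi(p)$ from level $\ell_n$ on lies in a step $m$ for which $m$
is a cut of $p$. That step keeps together the high block $k(m)$, so
the cut of $\varphi(p)$ is not exact.

\begin{lemma}\label{lem:shuffle}
Suppose that step $n$ of $\psi$ has a shuffled closing and that $n$
is an exact cut of $p$.
\begin{enumerate}
\item The pair $\psi(p)$ has a ghost at some level of this step.
\item Let $x$ be a ghost of $p$ at level $n$ on the side with letter
$0$, and suppose that $x(n+1)$ is shared. Then this step contains an
exact cut $m$ of $\psi(p)$ at which the position $\sigma_m$ is low on
both sides. Moreover, the continuations of the positions of
$0$-block $x(n)$ lie strictly between the continuations, on the other
side, of the positions $\sigma_m-1$ and $\sigma_m$ of level $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider position $r$ just after the first lift. Along $w^1$ it ends
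in block $\sigma_n-1$, so it is low on that side. Along $w^0$ it ends
in block $\sigma_n$, so it is not shared. This proves (1).

For (2), put $t=x(n)=x(n+1)$, and let $m$ be the level of lift (b)
for $t$. At level $\ell_{n+1}$, all positions in the blocks $\leq t$
are shared. The positions below $\sigma_m$ do not move again in this
step, and they lie below the image of $0$-block $t$. So they are
shared and $m$ is exact. Along $w^0$, position $\sigma_m$ ends in a
block $\leq t$. Along $w^1$, it ends above the image of $0$-block $t$
and no higher than the next spare, hence in block $t$.
\end{proof}

\subsection{Pauses}
The \emph{type} of a pair at level $n$ records the following finite
data:
\begin{itemize}
\item its two words below $n$ and its gaps at level $n$;
\item all equalities among the branches $t^a,t^b$ with $t<\theta_n$,
and the order of the low ones;
\item for each position that is not shared, the side that has the
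letter $0$ where it is separated.
\end{itemize}
The type at a level determines the types at earlier levels. A
\emph{pattern} at level $n$ is a set of one of three kinds.
\begin{enumerate}
\item[(A0)] All ascending pairs with a given type at $n$.
\item[(A1)] All ascending pairs with a given type and given letters
at $n$, where $n$ is an exact cut.
\item[(D)] All pairs descending from $n$ with a given type and given
letters at $n$, where $n$ is a cut and $\sigma_n<i(n)$ on both sides.
\end{enumerate}
A copy is \emph{admissible} for the pattern if it is trivial below
$n$ and, in cases (A1) and (D), the word $w_n^\varepsilon$ begins
with $\varepsilon$. An admissible copy maps the pattern into itself.
Here the last item of the type is preserved because of (C3).

Let $F$ be as in Theorem~\ref{thm:canonization}. Write it as the
projection of a closed set $C\subseteq X^2\times\N^\N$. For
$s\in\N^{<\N}$, let $F_s$ be the set of points having a witness in
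$C$ that extends $s$. Fix a bijection $\#:\N^{<\N}\to\N$. A
\emph{pause} is a couple $(B,s)$, where $B$ is a pattern at a level
$n\geq\#s$ and $B\cap F_s\neq\varnothing$. We call $s$ its
\emph{node}.

\begin{lemma}\label{lem:persistence}
After replacing $F$ and $C$ by their pullbacks under a suitable copy,
we have $\psi(B)\cap F_s\neq\varnothing$ for every pause $(B,s)$ and
every copy $\psi$ admissible for $B$.
\end{lemma}

\begin{proof}
Start with the identity copy $\varphi$. At stage $n$, run through the
finitely many $(B,s)$ with $B$ a pattern at level $n$ and
$\#s\leq n$, treating kind (A0) first. If some $\psi$ admissible for
$B$ satisfies $\varphi\psi(B)\cap F_s=\varnothing$, replace $\varphi$
by $\varphi\psi$. Each step changes only finitely often, so there is
a limit copy.

Once $(B,s)$ has been treated, the composition of all later factors
is admissible for $B$ and maps $B$ into itself. If a replacement was
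made, then $(B,s)$ is not a pause for the final pullback. If none was
possible, the conclusion holds for $(B,s)$.
\end{proof}

Pulling back preserves the hypothesis of
Theorem~\ref{thm:canonization}. We assume from now on that $F$ has
the property in Lemma~\ref{lem:persistence}.

\section{A Ramsey lemma}\label{sec:ramsey}

The next lemma will let two different pairs have a side in common.
Fix a level $\ell$. A \emph{configuration over} gaps $j<i$ of level
$\ell$ is a triple $(y,j',i')$ of the following form. The word $y$ is
defined on some $[\ell,m)$ with $m>\ell$. Along $y$, the gaps $j'$
and $\sigma_m$ are distinct refinements of $j$, and $i'$ refines $i$.
The configuration is \emph{lower} if $\sigma_m<j'$ and \emph{upper}
if $\sigma_m>j'$.

\begin{lemma}\label{lem:ramsey}
For every finite coloring of the configurations there is a copy
$\Phi$, trivial below $\ell$, with the following properties.
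\begin{enumerate}
\item For $n>\ell$, we have $\sigma_{\ell_n}=\beta_n(\sigma_n)$, and
$w_n^\varepsilon$ begins with $\varepsilon$.
\item For a configuration $(y,j',i')$ over $j<i$ ending at level $m$,
the color of its image $(\Phi(y),\beta_m(j'),\beta_m(i'))$ depends
only on $j$, $i$, and whether it is lower or upper.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Rules.} A \emph{move} from level $m$ is a nonempty word on some
$[m,m')$ together with a refinement $c(g)$ of every gap $g$ at level
$m$. Consecutive moves compose. A \emph{rule} $P$ assigns to each $m$
an ultrafilter $P_m$ on the moves from $m$. The product $PQ$ is the
iterated limit in which a move is drawn from $P$ and then a
subsequent move is drawn from $Q$. Rules form a compact Hausdorff
semigroup in which $P\mapsto PQ$ is continuous for each $Q$.

Fix a nonprincipal ultrafilter $\mathcal V$ on $\N$. For each
$p\geq1$, fix a nonprincipal ultrafilter $\mathcal U_p$ on
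$\{n:\sigma_n=p\}$. A \emph{sweep} from level $m$ makes three choices
for each $g=1,\dots,\theta_m-1$ in turn:
\begin{itemize}
\item a level from $\mathcal U_p$, where $p$ is the current image of
position $g$, at which it puts the letter $1$;
\item a number $c(g)$ from $\mathcal V$;
\item a level from $\mathcal U_{p'}$, where $p'$ is the new image of
$g$, at which it puts the letter $1$.
\end{itemize}
Finally it chooses $m'$ from $\mathcal V$. All other letters are $0$.
Each choice is almost surely as large as we wish in terms of the
earlier ones, so the outcome is almost surely a move. The iterated
limit defines a rule $T$.

The rules of the form $QT$ are a compact subsemigroup. By the
Ellis--Numakura lemma \cite{HindmanStrauss}, some $QT$ is idempotent.
Put $R=QTQ$ and $P=TR$. Then
\begin{equation}\label{eq:idempotent}
 P=TR,\qquad RP=R,\qquad PP=P.
\end{equation}

\emph{States.} A \emph{$2$-state} over $j<i$ is a word starting at
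level $\ell$, with one refinement of $j$ and one of $i$. A
\emph{$3$-state} has instead two refinements $g_1<g_2$ of $j$ and one
of $i$. Moves act on states. For a finite coloring $\chi$ of states
and a rule $Q$, let $Q\chi(x)$ be the $Q$-limit of the color of $x$
after a move. Then $(QQ')\chi=Q(Q'\chi)$. If $\chi$ colors
$3$-states, define $T^+\chi$ on $2$-states in the same way as
$T\chi$, except that the sweep chooses two successive numbers from
$\mathcal V$ for the first gap of the state.

Given a $3$-state and $\gamma\in\{g_1,g_2\}$, run a sweep until the
first level $m$ for $\gamma$ has been chosen. Stop just before the
letter at $m$. Replace each gap $g<\gamma$ by $c(g)$ and each gap
$g\geq\gamma$ by the current image of position $g$. Then $\gamma$
becomes $\sigma_m$, and the two other gaps of the state give a
configuration. Let $\chi_3$ record the limit colors of this
configuration for $\gamma=g_1$ and for $\gamma=g_2$. Put
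$\chi_2=T^+(R\chi_3)$. Let $\kappa(j,i)$ be the value of $P\chi_2$ at
the $2$-state with empty word.

\emph{Construction.} We build the steps $n\geq\ell$ of a provisional
copy. At stage $n$ we arrange that the image $x$ of every $d$-state
over $j<i$ ending at level $n$ satisfies
\begin{equation}\label{eq:states}
 \chi_d(x)=P\chi_d(x)=\kappa(j,i)\qquad(d=2,3).
\end{equation}
Only finitely many states occur at each stage. Every choice from an
ultrafilter can therefore be made \emph{typically}, that is, without
changing any of the finitely many limit colors under consideration.
We begin with a typical $P$-move, used as a common word. Since
$PP=P$, it gives \eqref{eq:states} for $n=\ell$.

At stage $n$, let $b(g)$ be the current boundary of block $g$, and
put $r=b(\sigma_n)$. Run two sweeps, one for $w^0$ and one for $w^1$.
Make their choices typically and in this order:
\begin{enumerate}
\item[(i)] the same choices in both, for all gaps below $r$;
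\item[(ii)] the first level for $r$ in $w^1$;
\item[(iii)] all choices of $w^0$ for the gaps $g\geq r$, including
the numbers $c^0(g)$;
\item[(iv)] the remaining choices of $w^1$, including the numbers
$c^1(g)$ for $g\geq r$;
\item[(v)] a common final level.
\end{enumerate}
The new boundaries, in increasing order, are the numbers $c(b(g))$
for $0<g<\sigma_n$, then $c^0(b(g))$ for $\sigma_n\leq g<\theta_n$,
and then $c^1(b(g))$ for $\sigma_n\leq g<\theta_n$. Conditions
(C1)--(C3) hold.

Each word, taken alone, is a typical sweep. Moreover, all the numbers
$c^0(b(g))$ and $c^1(r)$ are drawn from $\mathcal V$ between the two
levels that $w^1$ chooses for $r$. So each of them can also be made
typical as the number chosen for $r$ in the sweep $w^1$. Any two of
them can likewise be made typical as the two numbers chosen for $r$
in $T^+$.

Every $d$-state at level $n+1$ comes from a $d$-state at level $n$,
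with one exception. A $3$-state may come from a $2$-state whose first
gap is $\sigma_n$, by the letter $1$. In the ordinary case the value
of $R\chi_d$ after the sweeps is the old value of
$TR\chi_d=P\chi_d$. In the exceptional case it is the old value of
$T^+(R\chi_3)=\chi_2$. Both equal $\kappa(j,i)$. Append a typical
$R$-move to both words. Since $RP=R$, this gives \eqref{eq:states} at
stage $n+1$.

Finally we change the points at which the steps are divided. For
$n>\ell$, let $\ell_n$ be the level chosen in (ii) at stage $n$. Move
the boundaries to that level as in the definition of $\chi_3$, so
that the common word from (i) joins the preceding step. The resulting
copy $\Phi$ satisfies (1). The choices in (i) and (ii) can also be
made typical for the limits defining $\chi_3$. Then
\eqref{eq:states} gives (2).
\end{proof}

\section{Hexagons and descending pairs}\label{sec:descending}

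\subsection{Arrangements}
Consider a cycle with six vertices, one of them distinguished. An
\emph{arrangement} at level $\ell$ gives each vertex $v$ a word on
$[0,\ell)$ and gaps $j_v<i_v$ at level $\ell$. It gives each edge $e$
a pause of kind (A1) or (D) at a level $n<\ell$, with its two sides
assigned to the two ends of $e$. We require the following.
\begin{itemize}
\item The words at the ends of $e$ extend the words and letters
prescribed by the pause.
\item The gaps at each end refine the gaps $j(n),i(n)$ of that side.
\item The two words keep together position $\sigma_n-1$ of level $n$.
Its image is denoted by $r_e$.
\end{itemize}
There are two modifications. The distinguished vertex has two
different gaps $i_v$, one for each of its edges. Also, below a fixed
starting level, the two edges at a vertex may use different words.

To \emph{prolong} an arrangement, we extend its words, refine its
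gaps, and possibly replace pauses by later ones whose nodes extend
the old nodes. Refinements that we do not specify are arbitrary. An
edge whose two ends receive the same letters can always keep its
pause.

\begin{lemma}\label{lem:hexagon}
There is no infinite sequence of prolongations in which the node of
every edge is properly extended infinitely often.
\end{lemma}

\begin{proof}
In the limit, each edge determines a point of $X^2$. Its pauses
$(B,s)$ have levels tending to infinity. So members of the sets
$B\cap F_s$ converge to that point, and their witnesses converge as
well. Since $C$ is closed, the point is in $F$.

Finitely many letters do not affect $L_a$. The two edges at an
ordinary vertex therefore determine the same segment. At the
distinguished vertex they determine segments $I\subsetneq I'$. Going
around the cycle gives $I\,F\,I'$, contrary to the hypothesis on $F$.
\end{proof}

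A pair \emph{fits} an edge if it has the current words and gaps at
both ends. Let $(B,s)$ be the pause of the edge, at level $n$. An
\emph{open step of the edge} consists of its two current words from
level $n$ on, with divisions in which the current gaps $j_v,i_v$ at
each end are the boundaries numbered $j(n),i(n)$. Suppose that an
admissible copy $\psi$ closes such a step, and that $\Phi$ is trivial
below $\ell$. Then $\Phi\psi$ is admissible, so
Lemma~\ref{lem:persistence} gives
\begin{equation}\label{eq:resume}
 \text{a pair $p\in B$ such that $\Phi\psi(p)$ lies in $B\cap F_s$
 and fits the edge.}
\end{equation}

\subsection{Descending pairs}

\begin{proposition}\label{prop:descending}
The relation $F$ contains no descending pair.
\end{proposition}

\begin{proof}
Otherwise there is a pause of kind (D). Divide the six edges into
three \emph{groups} of two adjacent edges, so that the distinguished
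vertex is not the middle vertex of a group. We use arrangements in
which all pauses have kind (D) and all vertices have the same gap
$j$.

For an edge $e$ paused at level $n$, let $u_e$ be the image of
position $k(n)$. Thus $j\leq u_e\leq r_e$. One group is designated as
the \emph{bottom} group, and its two edges have the same value
$r_e=\rho$. An edge outside it is \emph{ready} if $\rho<u_e$.
Readiness persists as long as all six words keep $\rho$ together.

To start, put the same pause, at level $n$, on all six edges, and
choose a bottom group. We extend the words of each edge separately.
On the four edges outside the bottom group, let both sides make the
same late lift at $k(n)$. These edges are now ready, with $j=k(n)$.
Choose $N$ above all images of the positions $i(n)-1$. Let every side
lift at the image of its position $i(n)$, so late that $N$ and $N+1$
both refine $i(n)$. Pad with zeros to a common starting level. Put
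$i_v=N$, and use $N+1$ as the second gap at the distinguished vertex.

\medskip\noindent
\emph{Claim 1. Suppose that both edges of a group $G$ are ready.
There is a prolongation, with unchanged nodes, in which $G$ is the
bottom group and all other edges are ready. Outside $G$, only one
edge of the old bottom group may receive different words at its two
ends.}

\smallskip
We call this prolongation a \emph{jump by $G$}. Let $\ell$ be the
current level and $v$ the middle vertex of $G$. Consider an upper
configuration $(y,j',i')$ over $j<i_v$, ending at level $m$. An edge
$e\in G$ with pause $(B,s)$ \emph{accepts} it if some pair in
$B\cap F_s$ fits $e$ and has these properties:
\begin{itemize}
\item its side at $v$ continues with $y$ and has the gaps $j',i'$ at
level $m$;
\item it keeps $\rho$ together up to level $m$;
\item it has a cut at $m$, with the letter $0$ at $v$.
\end{itemize}
Color configurations by the set of edges that accept them, and take
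$\Phi$ from Lemma~\ref{lem:ramsey}.

Let $e\in G$ be paused at level $n$. Take an open step of $e$ with
$r=r_e+1$ and close it plainly. Close all later steps in the graded
way, with a parameter $\delta$ to be specified. Call this copy
$\psi$, and take $p$ from \eqref{eq:resume}.

Since $j\leq\rho<u_e$, the position $\rho$ lies in block $k(n)$,
below its center. The pair $p$ separates $k(n)$ at some level $n'>n$.
So $\psi(p)$ separates $\rho$ at a level $m$ of step $n'$, by the
lift of $w^\delta$ at the boundary of its block. The pattern $B$
determines which end of $e$ has the letter $0$ at $n'$. We can
therefore choose $\delta$ in advance so that this lift is not made at
$v$. The image of $j$ lies in the same block as that of $\rho$, and
the image of $j-1$ lies in a lower block. Hence $\sigma_m$ refines
$j$. Also $\sigma_m>j(m)$, since $\psi(p)$ is descending. The side of
$\psi(p)$ at $v$ thus gives an upper configuration, and $\Phi\psi(p)$
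shows that $e$ accepts its image under $\Phi$.

By Lemma~\ref{lem:ramsey}, the two edges of $G$ accept a common
configuration, ending at some level $m$. Extend the three words of
$G$ through level $m$ according to the two witnessing pairs, and use
the gaps of these pairs. Pause both edges at $m$. Give each remaining
vertex the letters of one of the two outer vertices of $G$, switching
from one to the other across an old bottom edge. The outer vertices
keep $\rho$ together up to $m$, and both have the letter $1$ at $m$.
So that edge can keep its pause. The new value of $\rho$ is
$\sigma_m-1$, and
\begin{equation}\label{eq:jump}
 j'\leq\sigma_m-1<\text{the image of the old position }j.
\end{equation}
Hence all edges outside $G$ are ready. This proves Claim~1.

\medskip\noindent
\emph{Claim 2. Suppose that all edges outside the bottom group are
ready, and let $e$ be one of them. There is a prolongation that
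properly extends the node of $e$ and in which all edges outside the
bottom group are again ready.}

\smallskip
Let $G$ be the group of $e$, and let $(B,s)$ be its pause, at level
$n$. A \emph{history} of length $m>n$ consists of the words below $m$
and the gaps at level $m$ of some pair in $B$. We build an admissible
copy $\psi$. For each history of length $m$ we also build a
prolongation to level $\ell_m$, disregarding the pause of $e$. In it
the ends of $e$ carry the image of the history under $\psi$, the
group $G$ is not the bottom group, and the edges of the third group
are ready.

For step $n$, close plainly an open step of $e$ with $r=r_e+1$. Give
every other vertex the letters of one of the ends of $e$, switching
across a bottom edge. This is allowed because $\rho<r$ does not move.

For a step $m>n$, treat the finitely many histories of length $m$ one
at a time. In the arrangement of the current history, make a jump by
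the group that is neither $G$ nor the bottom group. The ends of $e$
receive the same word. Append it to both words of the step, and to
all words in the arrangements of the other histories. The jump
prescribes the refinement of $j$, and that of $i_v$ for at most one
end $v$ of $e$. Refine the boundaries of the blocks accordingly. In
every arrangement, use the appropriate boundaries for $j$ and for the
gaps at the ends of $e$. By \eqref{eq:jump}, the new $\rho$ of the
current history lies in its block $k(m)$. It stays in that block
while the other histories are treated.

Now close the step plainly. Each history of length $m+1$ extends one
of length $m$, and we prolong the arrangement of the latter. If its
two letters at $m$ agree, give all vertices the same word. If they
differ, then $k(m)<\sigma_m$, so the closing lift does not move
$\rho$. We can then switch across a bottom edge as in step $n$. This
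completes the construction.

Lemma~\ref{lem:persistence} gives $p\in B$ and a proper extension
$s'$ of $s$ with $\psi(p)\in F_{s'}$. Choose a cut $m>\max(n,\#s')$
of $p$ with $\sigma_m<i(m)$ on both sides. The last level of step $m$
is then a cut of $\psi(p)$ that gives a pause of kind (D) with node
$s'$. Take the arrangement of the history of $p$ of length $m+1$, and
put this pause on $e$. One more jump, by the group that is neither
$G$ nor the bottom group, proves Claim~2.

\medskip
By Claim~1, any given edge can be moved out of the bottom group.
Claim~2 therefore lets us extend the nodes of all six edges in turn,
infinitely often. This contradicts Lemma~\ref{lem:hexagon}.
\end{proof}

\section{Ascending pairs}\label{sec:ascending}

\begin{proposition}\label{prop:ascending}
The relation $F$ contains no ascending pair.
\end{proposition}

\begin{proof}
Suppose that it does. By Lemma~\ref{lem:ghost}, an ascending pair has
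infinitely many exact cuts $n$ at which there is a ghost. At such a
cut the largest low branch of $L_a(n)\cup L_b(n)$ is a ghost. We say
that its side \emph{leads} at $n$.

There are a pause $(B_0,s_0)$ of kind (A0) and a choice of side,
called the \emph{leading side}, with the following property.
\begin{itemize}
\item[$(\dagger)$] For every pause $(B,s)$ of kind (A0) with
$B\subseteq B_0$ and $s\supseteq s_0$, some pair in $B\cap F_s$ has
infinitely many exact cuts at which this side leads.
\end{itemize}
Indeed, if the first side does not work for all pauses, then for some
pause $(B_0,s_0)$ the second side leads infinitely often in every
pair of $B_0\cap F_{s_0}$.

Name the vertices of the cycle, in order,
\[
 u_1,\quad u_2,\quad v_2,\quad u_2',\quad u_1',\quad v_1,
\]
with $v_1$ distinguished. The edges are $h=u_1u_2$ and $h'=u_1'u_2'$,
together with $e_\nu=v_\nu u_\nu$ and $e_\nu'=v_\nu u_\nu'$ for
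$\nu=1,2$. All pauses will have kind (A1). Those of $h$ and $h'$ have
ghosts on both sides. Those of $e_\nu$ and $e_\nu'$ have pattern
inside $B_0$ and node extending $s_0$. Their leading side is at
$v_\nu$, and it leads at the level of the pause.

If $h$ is paused at level $n$, let $g_\nu$ be the image at $u_\nu$ of
position $\sigma_n$. Let $z_\nu$ be the image at $v_\nu$ of the
largest low position in the pause of $e_\nu$. Define $g_\nu'$ and
$z_\nu'$ in the same way from $h'$ and $e_\nu'$. We consider the
inequalities
\begin{equation}\label{eq:invariant}
 r_{h'}<g_\nu\leq r_{e_\nu},\qquad
 z_\nu\leq g_\nu'\leq r_{e_\nu'}\qquad(\nu=1,2).
\end{equation}
We shall prolong any arrangement satisfying \eqref{eq:invariant} so
that the nodes of $h,e_1,e_2$ are properly extended and
\eqref{eq:invariant} holds with primed and unprimed objects
exchanged. Iterating this contradicts Lemma~\ref{lem:hexagon}.

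\medskip\noindent
\emph{The first arrangement.} Property $(\dagger)$ gives a pause for
the edges $e_\nu,e_\nu'$. We take it so late that $\sigma_n\geq2$.
Apply Lemma~\ref{lem:persistence} to $(B_0,s_0)$ and an admissible
copy whose nontrivial steps are shuffled. Lemmas~\ref{lem:ghost}
and~\ref{lem:shuffle} then give a pause with ghosts on both sides,
which we put on $h$ and $h'$.

Extend the words of each edge separately, by the following lifts on
both sides: $h$ at $r_h+1$, then $e_1,e_2$ at $1$, then $h'$ at
$r_{h'}+1$, then $e_1',e_2'$ at $1$. If each lift is late enough,
\eqref{eq:invariant} holds. Let every side make a late lift at the
image of its position $j(n)$, so that a single number refines all the
gaps $j(n)$. Treat the gaps $i(n)$ as in the proof of
Proposition~\ref{prop:descending}, and pad with zeros.

\medskip
Now suppose that \eqref{eq:invariant} holds. Throughout the
prolongation, $u_\nu'$ receives the same letters as $v_\nu$. So
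$e_\nu'$ keeps its pause, the inequality $g_\nu'\leq r_{e_\nu'}$
persists, and $g_\nu'$ may be followed along $v_\nu$. All six words
will keep $r_{h'}$ together, so $h'$ keeps its pause too.

\medskip\noindent
\emph{Step 1: three copies.} Suppose that the pause of $e_\nu$, at
level $n$, has no ghost on the side of $u_\nu$. In that case let
$v_\nu$ lift at the image of position $\sigma_n$, so late that this
image exceeds $j_{u_\nu}$. The vertices other than $v_\nu,u_\nu'$
receive zeros and keep their gaps. Let $\ell$ be the level reached
after doing this for $\nu=1,2$.

Take an open step of $h$ with $r=\min(g_1,g_2)$. Take an open step of
$e_\nu$ with $r=r_{e_\nu}+1$ if its side at $u_\nu$ has a ghost, and
with $r=j_{u_\nu}$ otherwise. The preceding lift makes the latter
choice possible. Use shuffled closings for these steps and for all
later ones. We obtain admissible copies $\psi_h,\psi_1,\psi_2$. Since
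\[
 z_\nu\leq g_\nu'\leq r_{e_\nu'}<z_\nu'<j_{v_\nu},
\]
the positions $g_\nu'$ and $z_\nu'$ lie in the same block as $z_\nu$.

\medskip\noindent
\emph{Step 2: a common continuation.} Consider a lower configuration
$(y,j',i')$ over $j_{u_\nu}<i_{u_\nu}$, ending at level $m$. The edge
$e_\nu$, with pause $(B,s)$, \emph{accepts} it if some pair in
$B\cap F_s$ fits $e_\nu$ and has these properties:
\begin{itemize}
\item its side at $u_\nu$ continues with $y$ and has the gaps $j',i'$
at level $m$;
\item the continuations of $g_\nu'$ and $z_\nu'$ at $v_\nu$ lie
strictly between the continuations at $u_\nu$ of the positions
$\sigma_m-1$ and $\sigma_m$ of level $m$.
\end{itemize}
Color configurations by the set of edges that accept them, and take
$\Phi$ from Lemma~\ref{lem:ramsey}.

Take $p$ from \eqref{eq:resume} for $e_\nu$ and $\psi_\nu$. Let $x$
be the largest low branch of $p$ at the level of the pause. Apply
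Lemma~\ref{lem:ghost} to $x$, and then Lemma~\ref{lem:shuffle}(2). We
get a level $m$ at which $\psi_\nu(p)$ has the second property above,
with position $\sigma_m$ low at $u_\nu$. The continuation of
$j_{u_\nu}-1$ lies in a fiber below the fiber over $x$, because the
side of $v_\nu$ leads. The continuation of $j_{u_\nu}$ is high. Hence
$\sigma_m$ refines $j_{u_\nu}$, and the side at $u_\nu$ gives a lower
configuration. Since $\Phi$ preserves the order of fibers,
$\Phi\psi_\nu(p)$ shows that $e_\nu$ accepts its image. By
Lemma~\ref{lem:ramsey}, the edge $e_\nu$ accepts the image of every
lower configuration over $j_{u_\nu}<i_{u_\nu}$.

Next take $p$ from \eqref{eq:resume} for $h$ and $\psi_h$. Put
$q=\Phi\psi_h(p)$, and choose a proper extension $s'$ of the node of
$h$ with $q\in F_{s'}$. Choose a ghost of $p$ at a level beyond
$\#s'$. Take the level so late that the images of all low positions
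of the pause have become shared. Lemmas~\ref{lem:ghost}
and~\ref{lem:shuffle}(2) give a later exact cut of $\psi_h(p)$ at
which position $\sigma$ is low on both sides. The images of
$j_{u_1}-1$ and $j_{u_2}-1$ are shared by then, so both sides give
lower configurations over their current gaps. Apply $\Phi$. We obtain
an exact cut $m$ of $q$, with ghosts on both sides, such that $e_\nu$
accepts the configuration of $q$ at $u_\nu$ for $\nu=1,2$. Let
$q_\nu$ be a witnessing pair.

Extend the words and gaps up to level $m$, following $q$ at $u_1,u_2$
and $q_\nu$ at $v_\nu$. At level $m$, give both $u_\nu$ and $v_\nu$
the letter of $q$ at $u_\nu$. Pause $h$ at $m$ with node $s'$. We
postpone refining the gaps at $v_\nu$ beyond level $m$.

The position $r_{h'}$ is shared in $q$, since it lies below the value
$r$ chosen for $h$. It is shared in $q_\nu$, since it lies below
$r_{e_\nu}$. So all six words have kept it together. From now on
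$r_h$ and $g_\nu$ refer to the new pause of $h$.

\medskip\noindent
\emph{Step 3: new pauses for $e_1$ and $e_2$.} Do the following first
for $\nu=1$ and then for $\nu=2$. Let $B_\nu$ be the pattern of kind
(A0) at level $m$ that contains $q_\nu$, and let $s$ be the node of
$e_\nu$. Then $(B_\nu,s)$ is a pause.

The two ends of $e_\nu$ have received the same word since level $m$.
Take an admissible copy whose step $m$ begins with this common word,
with the boundaries refined to agree with the current gaps at
$u_\nu$. By Lemma~\ref{lem:persistence}, some pair in $B_\nu\cap F_s$
has the current words at both ends and the current gaps at $u_\nu$.
Apply $(\dagger)$ to its pattern at the current level. We may thus
assume that its side at $v_\nu$ leads at infinitely many exact cuts.

Choose a proper extension $s''$ of $s$ such that this pair is in
$F_{s''}$. Follow the pair at $u_\nu$ and $v_\nu$, using its gaps,
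through an exact cut at which $v_\nu$ leads. Take the cut beyond
$\#s''$ and so late that the low position $g_\nu$ has become shared.
Pause $e_\nu$ there with node $s''$. Meanwhile give
$u_{3-\nu},v_{3-\nu},u'_{3-\nu}$ the letters of $u_\nu$. The pair has
the same type at level $m$ as $q_\nu$. So it keeps $r_{h'}$ together,
and all edges other than $e_\nu$ and $h'$ receive equal letters at
their ends.

That type also records that the continuations of $g_\nu'$ and
$z_\nu'$ lie strictly between those of $r_h$ and $g_\nu$. Since
$g_\nu$ is now shared, all four are shared, and their positions
satisfy
\[
 r_h<g_\nu',\qquad z_\nu'<g_\nu\leq r_{e_\nu}.
\]
The inequalities for $\nu=1$ persist while we treat $\nu=2$, because
$u_1,v_1,u_1'$ then receive the same letters. Together with
$g_\nu'\leq r_{e_\nu'}$, they give \eqref{eq:invariant} with the
primes exchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:canonization}]
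Replace $F$ by the pullback given by Lemma~\ref{lem:persistence}. Let
$\psi$ be a copy all of whose steps are shuffled. If a pair $p$ has
finitely many exact cuts, then $\psi(p)$ is descending. If it has
infinitely many, then $\psi(p)$ is ascending by
Lemma~\ref{lem:shuffle}(1). Propositions~\ref{prop:descending}
and~\ref{prop:ascending} show that $\psi(p)\notin F$ in both cases.
Properly nested segments have properly nested images, which are
inequivalent by hypothesis. Equal segments have equal images. The
composition of $\psi$ with the copy from Lemma~\ref{lem:persistence}
is therefore as required.
\end{proof}

\section{Consequences for the Borel reducibility hierarchy}
\label{sec:consequences}

\begin{corollary}\label{cor:dichotomy}
For every Borel equivalence relation $E$, exactly one of the
following holds: $E$ is pinned, or $\Seg\Bred E$. In particular, $E$
is pinned if and only if every Borel equivalence relation that
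reduces both to $E$ and to $=^+$ is pinned.
\end{corollary}

\begin{proof}
Use Theorem~\ref{thm:main}, the reduction $\Seg\Bred{=^+}$, and the
fact that pinnedness passes downward under Borel reductions.
\end{proof}

A \emph{basis} for the unpinned Borel equivalence relations is a
family of such relations with a member below each of them.

\begin{corollary}\label{cor:basis}
Every basis for the unpinned Borel equivalence relations has a member
that is Borel bireducible with $\Seg$. No two incomparable relations
form a basis.
\end{corollary}

\begin{proof}
Some member of the basis reduces to $\Seg$. By
Theorem~\ref{thm:main}, it is bireducible with $\Seg$ and reduces to
every other member.
\end{proof}

In particular, the two relations considered in
\cite{PanagiotopoulosShani} do not form a basis if they are
incomparable. We do not decide whether they are incomparable.

Theorem~\ref{thm:main} does not extend to analytic relations $E$.
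Consider the relation on countable linear orders that identifies
isomorphic orders and also identifies all ill-founded ones. It is
analytic and unpinned \cite[Example~1.3]{Shani}, and by boundedness
it has no perfect set of inequivalent points. The relation $\Seg$ has
such a perfect set by Silver's theorem, so it does not reduce to this
relation.

\end{document}
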